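# Vietoris–Rips complexes of spheres beyond the first critical scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Adamaszek, Adams and Frick on the second homotopy type of the Vietoris–Rips complexes and metric thickenings of $S^n$. In every dimension we find the exact interval on which this homotopy type persists: it ends at $\arccos(-1/(n-2+\sqrt5))$. We describe the transition at that scale and deduce that Hausmann's conjecture on monotone connectivity fails for round spheres, already for $S^3$. Finally, we pass the first accumulation point of critical diameters of $S^2$. At every scale in $(120^\circ,130^\circ]$, the Vietoris–Rips complex of $S^2$ is homotopy equivalent to $S^9$.

## 1. Introduction

Give the unit sphere $S^n\subset\mathbb R^{n+1}$ its geodesic metric. The simplices of the Vietoris–Rips complex $\mathrm{VR}_<(S^n;r)$ are the finite sets of diameter less than $r$. The metric thickening $M_<(S^n;r)$ of [AAF] is the space of probability measures supported on such sets, with the Wasserstein metric. Allowing diameter equal to $r$ gives $\mathrm{VR}_\le$ and $M_\le$. We often omit $S^n$ from the notation. Put
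$$\zeta_n=\arccos\frac{-1}{n+1},\qquad \xi_n=\arccos\frac{-1}{n-2+\sqrt5},$$
$$F_n=\mathrm{SO}(n+1)/A_{n+2},\qquad J_n=S^n*F_n\simeq\Sigma^{n+1}F_n .$$
Here $F_n$ is the space of regular $(n+1)$-simplices inscribed in $S^n$, and $\zeta_n$ is their diameter.

### Previous results

For the circle, all homotopy types are known, by Adamaszek–Adams [AA] for the complexes and Moy [Mo] for the thickenings. For $n\ge2$, the best results we know are the following.

* Adamaszek, Adams and Frick [AAF] showed that $M_<(r)\simeq S^n$ for $0<r\le\zeta_n$ and that $M_\le(\zeta_n)\simeq J_n$. Their Conjecture 5.7 states that all four spaces are homotopy equivalent to $J_n$ on some interval to the right of $\zeta_n$.
* Lim, Mémoli and Okutan [LMO] proved $\mathrm{VR}_<(r)\simeq S^n$ for $0<r\le\zeta_n$. Together with a theorem of Katz [K2], their work gives $\mathrm{VR}_<(S^2;r)\simeq J_2$ for $\zeta_2<r<\xi_2$.
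* Mémoli and Wang [MW] proved that the homotopy type of $\mathrm{VR}_<$ can change only at critical diameters or their limits. They showed that critical diameters first accumulate at $\zeta_{n-1}$, extending work of Katz [K1] on $S^2$, where this value is $2\pi/3$.
* The preprint [FP] constructs odd maps in both directions between $J_n$ and the thickenings at scales slightly above $\zeta_n$.
* Hausmann [H, (3.12)] conjectured that the connectivity of the Vietoris–Rips complex of a compact Riemannian manifold is nondecreasing in the scale. This holds for the circle [AA]. Virk [V] gave a counterexample with a specially constructed metric. For round spheres there are connectivity bounds [ABV], but to our knowledge monotonicity was open.

### New results

**Theorem A.** *Let $n\ge2$ and $\zeta_n<r<\xi_n$. Then $\mathrm{VR}_<(r)$, $\mathrm{VR}_\le(r)$, $M_<(r)$ and $M_\le(r)$ are all homotopy equivalent to $J_n$. So are $\mathrm{VR}_<(\xi_n)$ and $M_<(\xi_n)$.*

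This proves the conjecture of [AAF]. The next theorem shows that the interval is sharp. We write $D_5$ for the dihedral group of order 10.

**Theorem B.** *Let $n\ge2$, and let $r>\xi_n$ be sufficiently close to $\xi_n$. Up to homotopy, each of the four spaces is obtained from $J_n$ by attaching, along its boundary, an $(n+3)$-disc bundle over $\mathrm O(n+1)/(\mathfrak S_{n-1}\times D_5)$. The result is not homotopy equivalent to $J_n$.*

*If $n=3$ or $n\ge6$, then $\mathrm{VR}_<(S^n;\xi_n)$ is $(n+3)$-connected, whereas*
$$\pi_{n+3}\,\mathrm{VR}_<(S^n;r)\cong\mathbb Z/2 .$$
*So Hausmann's conjecture fails for these round spheres.*

On $S^3$ the connectivity drops from 6 to 5 at $\xi_3=3\pi/5$.

**Theorem C.** *For $2\pi/3<r\le\arccos(-9/14)$, and in particular for $120^\circ<r\le130^\circ$,*
$$\mathrm{VR}_<(S^2;r)\simeq M_<(S^2;r)\simeq S^9 .$$

Infinitely many critical diameters precede this interval. To our knowledge, no homotopy type of $\mathrm{VR}_<(S^n;r)$ with $n\ge2$ and $\zeta_{n-1}\le r<\pi$ was previously known. The $S^9$ is the unit sphere in the space of cubic forms on $\mathbb R^3$.

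Section 2 develops the deformation tools. Section 3 proves a sharp gap theorem for critical configurations, and Section 4 deduces Theorems A and B. Sections 5 and 6 prove Theorem C.

## 2. Deformations

We use the following known result.

**(F)** *The natural map $\mathrm{VR}_<(r)\to M_<(r)$ is a weak equivalence [G], and in fact a homotopy equivalence [AKV].*

The Wasserstein topology on measures on $S^n$ is the weak topology. Hence linear interpolation is continuous, and so is pushing forward by continuously varying maps. Suppose that $\psi_\mu(x)\ge0$ is jointly continuous in $(\mu,x)$ and that $\int\psi_\mu\,d\mu>0$. *Reweighting by $\psi_\mu$* means the linear homotopy from $\mu$ to $\psi_\mu\mu/\int\psi_\mu\,d\mu$. It is continuous and never enlarges supports. We write $\operatorname{diam}\mu$ for the diameter of the support.

### Stresses and taut sets

Fix $r\in(\pi/2,\pi)$ and put $s=-\cos r$. Let $A\subset S^n$ be nonempty and compact, with diameter at most $r$. A *contact* is a pair $x,y\in A$ with $x\cdot y=-s$. For a vector field $V$ on $S^n$, put
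$$D_V(x,y)=V(x)\cdot y+x\cdot V(y).$$
This is the derivative of $x\cdot y$ along the flow of $V$. The following notions all refer to the scale $r$.

* $A$ is *shrinkable* if some smooth $V$ has $D_V>0$ on all contacts.
* A *stress* on $A$ is a symmetric probability measure $w$ on ordered contacts such that $\int V(x)\cdot y\,dw=0$ for all $V$. For finite $A$, this says that $\sum_y w_{xy}(y+sx)=0$ for each $x$.
* $A$ is *taut* if $-sx\in\operatorname{conv}\{y\in A:x\cdot y=-s\}$ for every $x\in A$.

Conditions of this kind go back to [K1]. If tautness fails at $x$, then some tangent vector at $x$ has positive inner product with every point in contact with $x$.

**Lemma 2.1.** *If $A$ is not shrinkable, then it carries a stress and contains a taut set.*

*Proof.* The functions $D_V$ form a linear space of continuous functions on the compact set of contacts. This space contains no strictly positive function. By Hahn–Banach, a probability measure annihilates it. Symmetrizing gives a stress $w$.

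Let $B$ be the projection of $\operatorname{supp}w$ to $A$, and suppose that tautness of $B$ fails at $x$. By compactness, some $V$ has $V(x')\cdot y>0$ for all contacts $(x',y)$ of $B$ with $x'$ near $x$. Multiplying $V$ by a bump function at $x$ contradicts the stress condition. ∎

### Noncritical scales

Families of compact sets carry the Hausdorff metric.

**Lemma 2.2.** *Let $\mathcal F$ be a closed family of compact subsets of $S^n$ whose members of diameter at most $r$ are shrinkable at scale $r$. Then there are $\eta>0$ and a homotopy $H_t$, defined on the finitely supported $\mu$ with $\operatorname{supp}\mu\in\mathcal F$ and $\operatorname{diam}\mu\le r+\eta$, such that*
$$H_0\mu=\mu,\qquad \operatorname{diam}H_t\mu\le\max(\operatorname{diam}\mu,\,r-\eta),\qquad \operatorname{diam}H_1\mu\le r-\eta .$$
*It consists of a reweighting followed by a continuous motion of the atoms.*

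*Proof.* By compactness we can choose $\eta>0$, vector fields $V_1,\dots,V_k$, and open sets $U_i',U_i$ with $\overline{U_i'}\subset U_i$, having two properties:

1. Every member of $\mathcal F$ of diameter at most $r+\eta$ lies in some $U_i'$.
2. On a neighborhood $W_i$ of $\overline{U_i}$, the field $V_i$ decreases every distance in $[r-\eta,r+\eta]$ at rate at least 1.

Decrease $\eta$ so that a path starting in $U_i$, with speed at most $\sum_j\sup|V_j|$, stays in $W_i$ for time $2\eta$.

Choose continuous $\varphi_i:S^n\to[0,1]$ equal to 0 on $U_i'$ and to 1 off $U_i$. Put
$$m_i=\int\varphi_i\,d\mu,\quad a_i=(1-4km_i)_+,\quad b_i=\min\{1,(2-4km_i)_+\},\quad \psi_\mu=\Big(1-\sum_i b_i\varphi_i\Big)_+ .$$
Then $\int\psi_\mu\,d\mu\ge1-\sum b_im_i\ge\frac12$. Some $m_i$ vanishes, so $\sum a_i\ge1$. If $a_i>0$, then $b_i=1$, and so $\psi_\mu$ vanishes off $U_i$.

Reweight by $\psi_\mu$, and then follow the flow of $\sum a_iV_i$ for time $2\eta$. The coefficients $a_i$ are those of the original $\mu$. During the flow, every distance between atoms that lies in $[r-\eta,r+\eta]$ decreases at rate at least 1. ∎

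**Corollary 2.3.** *Let $\pi/2<a\le b<\pi$.*

1. *If there are no taut sets at scales in $[a,b]$, then all inclusions among the spaces $M_<(r)$ and $M_\le(r)$, for $r\in[a,b]$, are homotopy equivalences.*
2. *If no finite set carries a stress at a scale in $[a,b]$, then $\mathrm{VR}_<(a)\to\mathrm{VR}_<(b)$ is a homotopy equivalence.*
3. *If there is no taut set at scale $a$, then $\mathrm{VR}_<(a)\to\mathrm{VR}_\le(a)$ is a homotopy equivalence.*

Part 2 is also proved in [MW]. Part 3 uses a "bad simplex" argument, as in [HV].

*Proof.* (1) Apply Lemma 2.2 to the family of all nonempty compact sets. It shows that $M_\le(r-\eta)$ includes as a homotopy equivalence into both thickenings at each scale in $(r-\eta,r+\eta]$. Cover $[a,b]$ by finitely many of the intervals $(r-\eta,r+\eta)$.

(2) Let $M^N_<$ consist of the measures in $M_<$ with at most $N$ atoms. The same argument, for the family of sets with at most $N$ points, shows that $M^N_<(a)\to M^N_<(b)$ is a homotopy equivalence. A map $(D^k,\partial D^k)\to(\mathrm{VR}_<(b),\mathrm{VR}_<(a))$ lands in a finite subcomplex. Its image in $(M_<(b),M_<(a))$ therefore lies in some $(M^N_<(b),M^N_<(a))$, and so represents the trivial class. By (F), the original class is trivial. Now apply Whitehead's theorem.

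(3) The *core* of a simplex is the set of its vertices that belong to a contact within that simplex. Let $X_k$ be the subcomplex of simplices whose core has at most $k$ vertices. Then $X_0=\mathrm{VR}_<(a)$ and $\bigcup X_k=\mathrm{VR}_\le(a)$.

For a simplex $\sigma$ equal to its core, let $L_\sigma$ be the open Vietoris–Rips complex at scale $a$ of the set
$$\{z\in S^n:\operatorname{dist}(z,x)<a\text{ for all }x\in\sigma\}.$$
Then $X_k$ arises from $X_{k-1}$ by attaching $\sigma*L_\sigma$ along $\partial\sigma*L_\sigma$, for all such $\sigma$ with $k$ vertices.

Since $\sigma$ is not taut, some $x\in\sigma$ can be moved so as to shorten all its contacts. A sufficiently small such move gives a vertex of $L_\sigma$ that cones off any prescribed finite subcomplex of $L_\sigma$. So $L_\sigma$ is contractible, and each inclusion $X_{k-1}\to X_k$ is a homotopy equivalence. ∎

### Crossing a critical scale

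A *copy* of a finite set $C\subset S^n$ is its image under an orthogonal map. Call $C$ *maximal* if adding any point increases its diameter. Call it *rigid* if every sufficiently small perturbation of its points that does not increase the diameter is a copy of $C$.

Let $\Gamma\subset \mathrm O(n+1)$ be the symmetry group of $C$, and let $\Delta(C)$ be the simplex of probability measures on $C$. Put
$$E=\mathrm O(n+1)\times_\Gamma\Delta(C).$$
This is a disc bundle over the space of copies of $C$, and it maps naturally to the space of measures.

**Proposition 2.4.** *Let $C$ be maximal and rigid, of diameter $r_0\in(\pi/2,\pi)$. Suppose that every taut set at scale $r_0$ is a copy of $C$, and that there are no taut sets at slightly larger scales. For small $\eta>0$, the space $Y_\eta=M_\le(r_0+\eta)$ has a subspace $Z_\eta$ such that:*

1. *$M_<(r_0)\subset Z_\eta$, and this inclusion is a homotopy equivalence;*
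2. *$(E,\partial E)\to(Y_\eta,Z_\eta)$ is an isomorphism on homology.*

*Proof.* Let $N=|C|$, and fix $\rho>0$ much smaller than the distances in $C$. Call a compact set *near* if it comes within distance at most $2\rho$ of every point of some copy of $C$, and *far* otherwise. Subsets of far sets are far.

If $\rho$ is small enough, a near set of diameter at most $r_0$ contains a copy of $C$ by rigidity, and equals it by maximality. By compactness, near sets of diameter at most $r_0+\eta$ therefore converge uniformly to copies of $C$ as $\eta\to0$. Choose $\eta_0>0$ so that, for $\eta\le\eta_0$, they lie at Hausdorff distance less than $\rho$ from copies of $C$, and so that there are no taut sets at scales in $(r_0,r_0+\eta_0]$.

Among sets of diameter at most $r_0+\eta_0$, nearness is then both an open and a closed condition. A near set consists of $N$ small clusters, and a subset of it is near exactly when it meets every cluster.

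Let $Z_\eta\subset Y_\eta$ consist of the measures with far support. By Lemma 2.1, we may apply Lemma 2.2 to the family of far sets of diameter at most $r_0+\eta_0$, at each scale in $[r_0,r_0+\eta_0]$. The resulting homotopies keep supports far, since they only pass to subsets and move points continuously. So the inclusions
$$M_<(r_0)\to Z_\eta\to Z_{\eta_0}$$
are homotopy equivalences. This proves (1). By Corollary 2.3(1), $Y_\eta\to Y_{\eta_0}$ is also a homotopy equivalence.

Let $Q_\eta=Y_\eta\setminus Z_\eta$. For $\mu\in Q_\eta$, let $m(\mu)$ be the least of its cluster masses $m_1,\dots,m_N$. Put $m=0$ on $Z_\eta$. The set $Q_\eta$ is open, and the cluster masses vary continuously on it. A limit of measures with $m\ge c>0$ has near support. Hence $m$ is continuous on $Y_\eta$.

Rescaling the clusters to have masses $(m_i-tm)/(1-tNm)$, for $0\le t\le1$, deformation retracts $\{m<1/N\}$ onto $Z_\eta$. This is continuous at $Z_\eta$ because the displacement tends to zero with $m$. Write $Q'_\eta=Q_\eta\cap\{m<1/N\}$. By excision,
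$$H_*(Y_\eta,Z_\eta)\cong H_*(Q_\eta,Q'_\eta).$$
In particular, $(Q_\eta,Q'_\eta)\to(Q_{\eta_0},Q'_{\eta_0})$ is a homology isomorphism.

Regard the interior $E^\circ$ of $E$ as a subspace of $Q_\eta$. There is a retraction $R:Q_\eta\to E^\circ$ preserving $m$. To define it, take the $N$ cluster barycenters, project this tuple to the nearest copy of $C$, and place the cluster masses there. The projection is continuous for small $\rho$, since the labelled copies of $C$ form a compact submanifold of $(\mathbb R^{n+1})^N$.

If $\eta$ is small enough, the linear homotopy from $\mu$ to $R\mu$ stays in $Q_{\eta_0}$ and preserves $m$. So the homology isomorphism above factors through
$$R_*:H_*(Q_\eta,Q_\eta')\to H_*(E^\circ,E^\circ\cap Q_\eta').$$
Thus $R_*$ is injective. Since $R$ is a retraction, $R_*$ is an isomorphism, inverse to the map induced by inclusion. The same excision identifies its target with $H_*(E,\partial E)$. This proves (2). ∎

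## 3. The first two taut configurations

Let $n\ge2$. Fix a scale $r\in(\pi/2,\pi)$ and put
$$s=-\cos r,\qquad \varepsilon=1/s-n,\qquad \gamma=(\sqrt5-1)/2.$$
The parameter $\varepsilon$ decreases as $r$ increases. It equals $1$ at $\zeta_n$, and $\sqrt5-2=\gamma^3$ at $\xi_n$.

As in Lovász's umbrella construction [L1], replace each $x\in S^n$ by $(x,\sqrt s)/\sqrt{1+s}\in\mathbb R^{n+2}$, and put $u=(0,\sqrt{1+1/s})$. The sphere becomes
$$\{x:|x|=1,\ u\cdot x=1\},\qquad\text{with } |u|^2=n+1+\varepsilon .$$
In these coordinates:

* diameter at most $r$ means that all inner products are nonnegative;
* contacts are orthogonal pairs;
* tautness means that each $u-x$ lies in the cone generated by the points in contact with $x$;
* if the original set has $0$ in its convex hull, then $u$ lies in the cone generated by the new set.

We will repeatedly use one observation. Suppose that $y_1,\dots,y_k$ are unit vectors with nonnegative inner products, that $b=\sum a_jy_j$ with $a_j\ge0$, and that $b\cdot y_j=1$ for all $j$. Then
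$$a_j\le1,\qquad |b|^2=\sum a_j\le k,\tag{3.1}$$
and $|b|^2=k$ exactly when the $y_j$ are orthonormal.

At scale $\zeta_n$, the regular simplex becomes an orthonormal basis. At scale $\xi_n$, define
$$\Pi_n=\{e_1,\dots,e_{n-1},p_1,\dots,p_5\}\subset\mathbb R^{n-1}\oplus\mathbb R^3 .$$
Here the $e_k$ are an orthonormal basis of $\mathbb R^{n-1}$. The $p_j\in\mathbb R^3$ are unit vectors forming a regular pentagon, with $p_j\cdot p_{j+1}=\gamma$ and $p_j\cdot p_{j+2}=0$, indices modulo 5. We take $u=\sum e_k+u'$, where
$$u'=\tfrac1{\sqrt5}\sum_i p_i=p_j+\gamma(p_{j+2}+p_{j-2}),\qquad |u'|^2=\sqrt5 .\tag{3.2}$$
Geometrically, $\Pi_n$ is an iterated pyramid over a pentagon. Such pyramids appear in [L2, MW].

**Lemma 3.1.** *The regular simplex and $\Pi_n$ are maximal and rigid. A compact subset of $S^n$ of diameter at most $\zeta_n$ with $0$ in its convex hull is a regular $(n+1)$-simplex.*

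*Proof.* Both configurations generate self-dual cones. For $\Pi_n$, this holds because the facets of the pentagonal cone lie in the planes $p_j^\perp$. A point $z$ that can be added is therefore a nonnegative combination of the given points. Since $u\cdot z=1$, the combination is convex. Since $|z|=1$, the point $z$ is one of the given points. This proves maximality.

For the last assertion, work at scale $\zeta_n$ and write $u$ as a nonnegative combination of at most $n+2$ points of the set. As $|u|^2=n+2$, these points form an orthonormal basis by (3.1). By maximality they are the whole set. Rigidity of the simplex follows, since its small perturbations still have $0$ in their convex hulls.

For $\Pi_n$ we use the usual first-order argument from tensegrity theory. Suppose that rigidity fails along a sequence of perturbations. Rotate each to be as close as possible to $\Pi_n$, and pass to a limit of the normalized displacements. We get a nonzero velocity $(\dot x)_{x\in\Pi_n}$, orthogonal to all infinitesimal rotations fixing $u$, such that
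$$\dot x\cdot x=\dot x\cdot u=0,\qquad \dot x\cdot y+x\cdot\dot y\ge0\ \text{ on contacts}.$$
Give the contacts of types $ee$, $ep$ and $pp$ the weights $w=1$, $1/\sqrt5$ and $\gamma/\sqrt5$. By (3.2), $\sum_yw_{xy}y$ is a multiple of $u-x$. So the weighted sum of the inequalities is zero, and each is an equality.

We may now subtract an infinitesimal rotation of $\mathbb R^{n+2}$, applied also to $u$, to make all $\dot e_k=0$. Then $\dot u$ and the $\dot p_j$ lie in $\mathbb R^3$, and $\dot u\perp u'$. Subtracting a rotation of $\mathbb R^3$ makes $\dot u=0$. Each $p_j$ now moves on a circle about $u'$, and the five contacts force equal angular speeds. So the original velocity was an infinitesimal rotation fixing $u$, a contradiction. ∎

The next two estimates do not depend on the dimension.

**Lemma 3.2.** *Let $y_0,\dots,y_n$ be linearly independent unit vectors with nonnegative inner products, generating a cone $K$. Let $b=\sum a_jy_j$ satisfy $a_j>0$, $b\cdot y_j=1$ and $|b|^2=n+\varepsilon$, where $\varepsilon>0$.*

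1. *The distance $\rho$ from $b$ to the relative boundary of $K$ satisfies $\rho^2\ge\varepsilon$. If equality holds and $b'$ is a nearest boundary point, then for some $i$ the vectors $y_j$, $j\ne i$, are orthonormal, are orthogonal to $b-b'$, and sum to $b'$.*
2. *If $\omega=\sum a_jf_jy_j$ with $f_j\in\mathbb R$, then $\max_j|\omega\cdot y_j|\ge\varepsilon\max_j|f_j|$.*

*Proof.* (1) A nearest boundary point $b'$ lies in a facet, generated by the $y_j$ with $j\ne i$. The ball of radius $\rho$ about $b$ lies in $K$, so $b-b'$ is orthogonal to this facet. Hence $b'\cdot y_j=1$ for $j\ne i$. By (3.1), $|b'|^2\le n$, so $\rho^2=|b|^2-|b'|^2\ge\varepsilon$. The equality case also follows from (3.1).

(2) Normalize so that $\max|f_j|=1=-f_i$, and put $t=\max|\omega\cdot y_j|$. Since $\sum_{j\ne i}a_j\,y_j\cdot y_i=1-a_i$, we have $-t\le\omega\cdot y_i\le1-2a_i$. Thus
$$2a_i\le1+t .$$
Write $b+\omega=\sum c_jy_j$, where $c_j=a_j(1+f_j)\ge0$ and $c_i=0$. The numbers $q_j=(b+\omega)\cdot y_j$ lie in $[1-t,1+t]$ and satisfy $c_j\le q_j$. Therefore
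$$\sum_j a_jq_j=b\cdot(b+\omega)=\sum_j c_j\le\sum_{j\ne i}q_j .$$
Using $a_j\le 1$ and $\sum a_j=n+\varepsilon$, we obtain
$$a_i(1-t)\le a_iq_i\le\sum_{j\ne i}(1-a_j)q_j\le(a_i-\varepsilon)(1+t).$$
So $\varepsilon(1+t)\le2a_it\le(1+t)t$, and $t\ge\varepsilon$. ∎

**Theorem 3.3.** *There is $\eta>0$ such that the only taut sets at scales in $(\pi/2,\xi_n+\eta)$ are the regular simplices, at scale $\zeta_n$, and the copies of $\Pi_n$, at scale $\xi_n$.*

*Proof.* Let $A$ be taut, with $\varepsilon>0$.

**Step 1: two inequalities.** Fix $x\in A$ and put $b=u-x$, so that $|b|^2=n+\varepsilon$. By tautness and Carathéodory's theorem, $b=\sum a_jy_j$, where $a_j>0$ and the $y_j\in A\cap x^\perp$ are linearly independent. We have $b\cdot y_j=1$. By (3.1) there are exactly $n+1$ vectors $y_j$, so they form a basis of $x^\perp$, and $\varepsilon\le1$. In particular, every point of $A$ has at least $n+1$ contacts.

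Let $z\in A\setminus\{x\}$ and put
$$g=x\cdot z\in[0,1),\qquad \omega=z-gx,\qquad h_j=\omega\cdot y_j=z\cdot y_j\ge0,\qquad H=\max_j h_j .$$
Then $|\omega|^2=1-g^2$ and $\sum a_jh_j=b\cdot\omega=1-g$.

With $K$ and $\rho$ as in Lemma 3.2, the point $b'=b-\rho\,\omega/|\omega|$ lies in $K$. So $b'\cdot\omega\ge0$, which gives
$$\frac{1-g}{1+g}\ge\rho^2\ge\varepsilon,\qquad\text{hence}\qquad g\le\frac{1-\varepsilon}{1+\varepsilon}.\tag{3.3}$$
Thus $A$ is uniformly separated, and so finite. (A separation estimate also underlies the finiteness theorem of [MW].)

Write $\omega=\sum a_jf_jy_j$. Then $1-g^2=\sum a_jf_jh_j\le(1-g)\max f_j$, so $\max f_j\ge1+g$. The inner products of $\omega-\frac H2b$ with the $y_j$ lie in $[-\frac H2,\frac H2]$. Applying Lemma 3.2(2) to this vector gives $f_j-\frac H2\le\frac{H}{2\varepsilon}$. Hence
$$1+g\le H\,\frac{1+\varepsilon}{2\varepsilon}.\tag{3.4}$$

**Step 2: the gap.** If $\varepsilon=1$, then (3.3) shows that $A$ is an orthonormal basis, that is, a regular simplex.

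Suppose that $\varepsilon<1$. By (3.1), the $y_j$ are not orthonormal. So we can choose distinct $x,z\in A$ maximizing $g$, and then $g>0$. The point $z$ is not one of the $y_j$ belonging to this $x$, so $H\le g$. Now (3.3) and (3.4) give
$$\frac{2\varepsilon}{1-\varepsilon}\le g\le\frac{1-\varepsilon}{1+\varepsilon}.$$
Hence $\varepsilon^2+4\varepsilon-1\le0$, that is, $\varepsilon\le\sqrt5-2$.

**Step 3: equality.** Suppose that $\varepsilon=\gamma^3$. Then $g=H=\gamma$, $\rho^2=\varepsilon$ and $b'\cdot\omega=0$. Since $\omega$ is nonnegative on $K$, the point $b'$ is a nearest boundary point. Take $i$ as in Lemma 3.2(1). The $y_j$ with $j\ne i$, together with $\omega/|\omega|$, form an orthonormal basis of $x^\perp$. In particular $h_j=0$ for $j\ne i$, and $h_i=\gamma$.

The component of $y_i$ along $\omega/|\omega|$ is $\gamma/\sqrt{1-\gamma^2}=\sqrt\gamma$. Put $t_j=y_i\cdot y_j\ge0$ for $j\ne i$. The equations $|y_i|=1$ and $b\cdot y_i=1$ give
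$$\sum t_j^2=1-\gamma=\gamma^2,\qquad \sum t_j=1-\rho\sqrt\gamma=\gamma .$$
So exactly one $t_l$ is nonzero, and it equals $\gamma$.

Thus $x,z,y_i,y_l$ have the Gram matrix of $p_1,p_2,p_3,p_4$. The other $n-1$ vectors $y_j$ are orthonormal and orthogonal to these four. After an orthogonal map, $A$ contains $\Pi_n\setminus\{p_5\}$. These points span $\mathbb R^{n+2}$, so they determine $u$.

A point of $A$ orthogonal to $p_2$ has nonnegative inner products with $p_1$, $p_3$ and the $e_k$. It therefore lies in the cone on $e_1,\dots,e_{n-1},p_4,p_5$. As in Lemma 3.1, it is one of these $n+1$ vectors. Since $p_2$ has at least $n+1$ contacts, $p_5\in A$. By maximality, $A=\Pi_n$.

**Step 4: scales just above $\xi_n$.** Suppose that there are taut sets $A_\nu$ at scales $r_\nu>\xi_n$ tending to $\xi_n$. By (3.3), we may assume that they have a fixed cardinality and a fixed contact graph $G$, and that they converge without collisions. The limit is taut using only the contacts in $G$. So we may take it to be $\Pi_n$.

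Each $p_j$ has exactly $n+1$ contacts in $\Pi_n$, so they all belong to $G$. For $l\ne k$, the vector $u-e_k$ has positive $e_l$-coordinate, so the contact $e_ke_l$ also belongs to $G$. Hence $G$ is the whole contact graph of $\Pi_n$.

It follows that $A_\nu$ consists of $n-1$ orthonormal vectors and five unit vectors in their orthogonal complement $\mathbb R^3$. The five have inner product 1 with an axis vector of squared length $2+\varepsilon_\nu$. Each of their five contacts subtends an angle $\theta$ about this axis with $\cos\theta=-1/(1+\varepsilon_\nu)$. These angles are close to $4\pi/5$ and sum to $4\pi$. So $\theta=4\pi/5$ and $\varepsilon_\nu=\sqrt5-2$, a contradiction. ∎

## 4. Proofs of Theorems A and B

We return to the coordinates $S^n\subset\mathbb R^{n+1}$. By Lemma 3.1 and Theorem 3.3, Proposition 2.4 applies at both $\zeta_n$ and $\xi_n$.

**Proof of Theorem A.** Apply Proposition 2.4 to the regular simplex, and write $Y=Y_\eta$ and $Z=Z_\eta$. By Lemma 3.1 and compactness, for small $\eta$ no far set of diameter at most $\zeta_n+\eta$ has $0$ in its convex hull. So the normalized barycenter defines a map $\beta:Z\to S^n$.

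On $M_<(\zeta_n)$, reweight $\mu$ by $(x\cdot\beta(\mu))_+$, and then move linearly to the Dirac mass at $\beta(\mu)$. The second step is allowed because $\zeta_n>\pi/2$. Hence $\beta$ is a homotopy equivalence on $M_<(\zeta_n)$, and therefore on $Z$.

It follows that $\mathrm{VR}_<(r)$ is simply connected for every $r\ge\zeta_n$. Indeed, subdividing edges at midpoints moves any edge loop into $\mathrm{VR}_<(\zeta_n)\simeq S^n$.

The barycenter identifies each fiber of $E$ with a Euclidean regular simplex. Radial rescaling then gives $E\cong F_n\times D^{n+1}$, and $\beta$ restricts on $\partial E$ to the projection $F_n\times S^n\to S^n$. As in [AAF], we obtain
$$Z\cup_{\partial E}E\simeq S^n\cup_{F_n\times S^n}(F_n\times D^{n+1})\cong S^n*F_n=J_n .$$
The map $Z\cup_{\partial E}E\to Y$ is a homology isomorphism by Proposition 2.4. By Corollary 2.3(1) and (F), $Y\simeq\mathrm{VR}_<(\zeta_n+\eta)$. So both spaces are simply connected and have CW homotopy type. Whitehead's theorem gives $Y\simeq J_n$.

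There are no taut sets at scales in $(\zeta_n,\xi_n)$. Corollary 2.3 and (F) therefore give the result for all four spaces on this interval, and show that the inclusions between the complexes $\mathrm{VR}_<(r)$ there are homotopy equivalences. Their union $\mathrm{VR}_<(\xi_n)$ thus has the same homotopy type. By (F), so does $M_<(\xi_n)$. ∎

**Proof of Theorem B.** Apply Proposition 2.4 to $\Pi_n$, which has $n+4$ points and symmetry group $\Gamma=\mathfrak S_{n-1}\times D_5$. Now $Z\simeq J_n$ by Theorem A. As before, Whitehead's theorem gives $Y\simeq Z\cup_{\partial E}E$. By Theorem 3.3, Corollary 2.3 and (F), all four spaces at scales just above $\xi_n$ are homotopy equivalent to $Y$.

The base $\mathrm O(n+1)/\Gamma$ is connected, because $\Gamma$ contains a reflection. The disc bundle $E$ is orientable exactly when every element of $\Gamma\cap\mathrm{SO}(n+1)$ permutes $\Pi_n$ evenly. All elements of $D_5$ permute the pentagon evenly, so the bundle is orientable for $n=2$. For $n\ge3$, a transposition of two $e_k$ combined with a reflection of the pentagon is an odd permutation of determinant $+1$. The Thom isomorphism with local coefficients gives $H_k(Y,Z)=0$ for $k<n+3$, and
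$$H_{n+3}(Y,Z)\cong\begin{cases}\mathbb Z,&n=2,\\ \mathbb Z/2,&n\ge3.\end{cases}$$

Next, $F_n=\mathrm{Spin}(n+1)/\widetilde A$, where $\widetilde A$ is a double cover of $A_{n+2}$. This cover does not split, since $(12)(34)$ acts as a half-turn in a plane and its lifts have order 4. The group $\mathrm{Spin}(n+1)$ is 2-connected, so $H_i(F_n)\cong H_i(\widetilde A)$ for $i\le2$.

For $n=2$, the group $\widetilde A$ is binary tetrahedral, with $H_1=\mathbb Z/3$ and $H_2=0$. For $m\ge5$, the group $A_m$ is perfect. By Schur's theorem its multiplier is $\mathbb Z/2$, except that it is $\mathbb Z/6$ for $m=6,7$. So for $n\ge3$,
$$H_1(F_n)=0,\qquad H_2(F_n)\cong\begin{cases}\mathbb Z/3,&n=4,5,\\0,&\text{otherwise.}\end{cases}$$

Since $\widetilde H_{n+1+i}(J_n)\cong\widetilde H_i(F_n)$, the pair $(Y,Z)$ gives an exact sequence
$$H_2(F_n)\to H_{n+3}(Y)\to H_{n+3}(Y,Z)\to H_1(F_n).$$
For every $n\ge2$, it shows that $H_{n+3}(Y)$ surjects onto $\mathbb Z/2$. The group $H_{n+3}(J_n)\cong H_2(F_n)$ does not, so $Y\not\simeq J_n$.

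If $n=3$ or $n\ge6$, both outer groups vanish. By the Hurewicz theorem, $J_n$ is then $(n+3)$-connected, while $Y$ is $(n+2)$-connected with $\pi_{n+3}(Y)\cong\mathbb Z/2$. ∎

## 5. A gap above $2\pi/3$ on the two-sphere

**Theorem 5.1.** *No finite subset of $S^2$ carries a stress at a scale $r$ with $\frac12<s\le\frac9{14}$, where $s=-\cos r$.*

A stress will give a weighted planar graph with a large spectral gap. Planarity forces some vertex to have large weight, while the absence of triangles of contacts forces all weights to be small.

A *balanced net* is a finite graph embedded in $S^2$, with geodesic edges of lengths $\theta_e<\pi$ and weights $w_e>0$, such that the weighted unit tangents sum to zero at each vertex. For a function $f$ on the vertices, put
$$q(f)=\sum_{e=xy}w_e\,\frac{2f(x)f(y)-\cos\theta_e\,(f(x)^2+f(y)^2)}{\sin\theta_e}=\sum_ew_e\int_e(f^2-f'^2).$$
In the integral, $f$ is extended over each edge as the restriction of a linear function.

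We use a consequence of Minkowski's mixed volume inequality; see Izmestiev [I, §2.3 and Appendix], and Lovász [L3].

**(M)** *For a three-dimensional convex polytope, the Hessian of the volume with respect to the support numbers has exactly one positive eigenvalue.*

This Hessian is the form $q$ of the net cut out on $S^2$ by the normal fan, weighted by the edge lengths of the polytope.

**Lemma 5.2.** *For every balanced net, $q$ has at most one positive eigenvalue.*

*Proof.* First suppose that all degrees are at least 3 and that the net contains three great circles with linearly independent normals. We use Maxwell's construction. Assign vectors $v_F\in\mathbb R^3$ to the faces so that crossing an edge $e$ from $F$ to $F'$ gives $v_{F'}-v_F=w_e\nu_e$. Here $\nu_e$ is the unit normal to the plane of $e$ pointing into $F'$. Such an assignment exists, because balancing makes the increments sum to zero around each vertex.

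The function equal to $v_F\cdot x$ on the cone over $F$ is continuous, and it has a strictly convex crease along each edge. It is convex on generic lines, hence convex. So it is the support function of a polytope with edge vectors $\pm w_e\nu_e$. Our assumptions ensure that this polytope is three-dimensional and that its facet normals are exactly the vertices of the net. Thus (M) applies.

In general, superimpose finitely many great circles, each of weight $t>0$. Choose them so that their normals span $\mathbb R^3$, every old vertex lies on one of them, and none contains an old edge. Subdivide at all crossings. The new net satisfies the assumptions above.

Extend $f$ along the old edges as before, and by zero at the remaining new vertices. The new form evaluated on this extension is $q(f)+tq_1(f)$, where $q_1$ does not depend on $t$. If $q$ were positive definite on a plane, the new form would be too for small $t$. This is a contradiction. ∎

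*Proof of Theorem 5.1.* Let $w$ be a stress on a finite set $A$. Put $\mu_x=\sum_yw_{xy}$, so that $\sum\mu_x=1$. Discard the points with $\mu_x=0$, and let $\mu_*=\max\mu_x$.

**Step 1: a spectral gap.** Let $\delta=\pi-r$. The sets $A$ and $-A$ are at distance $\delta$. On $A\cup(-A)$, join $x$ to $-y$ by a geodesic edge of weight $w_{xy}$ whenever $w_{xy}>0$. All edges have length $\delta$.

This graph is embedded. Suppose that the edges $[x,-y]$ and $[x',-y']$ meet at $o$. The broken paths $x,o,-y'$ and $x',o,-y$ have total length $2\delta$, and each has length at least $\delta$. So both are minimizing geodesics. This forces the edges to coincide or $o$ to be a common endpoint.

The stress condition says that this net is balanced. Since $q(1)>0$, Lemma 5.2 shows that $q\le0$ on the $q$-orthogonal complement of the constants. Explicitly,
$$\sum_{x,y\in A}w_{xy}\big(f(x)-f(-y)\big)^2\ge(1-s)\sum_{x\in A}\mu_x\big(f(x)^2+f(-x)^2\big)\tag{5.1}$$
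whenever $\sum_x\mu_x(f(x)+f(-x))=0$.

**Step 2: all weights are small.** Let $T$ be the symmetric matrix with entries $w_{xy}/\sqrt{\mu_x\mu_y}$, indexed by $A$. It has the unit eigenvector $(\sqrt{\mu_x})$ with eigenvalue 1. Applying (5.1) to odd functions shows that all its eigenvalues are at least $-s$.

Three unit vectors cannot have all pairwise inner products equal to $-s<-\frac12$. Hence both $T$ and $T^3$ have zero diagonal. The polynomial
$$(t+s)(t-s/2)^2=t^3-\tfrac34s^2t+\tfrac14s^3$$
is nonnegative on the spectrum of $T$. Evaluate it at $T$, take the diagonal entry at $x$, and keep only the contribution of the eigenvector $(\sqrt{\mu_x})$. This gives $s^3/4\ge\mu_x(1+s)(1-s/2)^2$, so
$$\mu_*\le\frac{s^3}{(1+s)(2-s)^2}<\frac12 .\tag{5.2}$$

**Step 3: some weight is large.** We use the method of Spielman and Teng [ST]. By Koebe's circle packing theorem, the vertices $v$ of our planar graph can be represented by closed caps in $S^2$ with disjoint interiors, so that adjacent caps are tangent. Let $c_v\in S^2$ be their centers and $\rho_v$ their chordal radii. A cap has area $\pi\rho_v^2$, so $\sum\rho_v^2\le4$.

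After a Möbius transformation, we may assume that $\sum_x\mu_x(c_x+c_{-x})=0$. To see this, let $g_a$ be the hyperbolic translation of the unit ball taking $0$ to $a$. Let $B(a)$ be the same weighted sum for the images of the caps under $g_a$. As $a\to z\in S^2$, every cap not containing $-z$ shrinks to $z$. At most two caps contain $-z$, so $\liminf B(a)\cdot a\ge2-4\mu_*>0$. By Brouwer's theorem, $B$ has a zero.

Apply (5.1) to the three coordinates of $v\mapsto c_v$, and add:
$$2(1-s)\le\sum_{x,y}w_{xy}|c_x-c_{-y}|^2\le2\sum_{x,y}w_{xy}(\rho_x^2+\rho_{-y}^2)\le8\mu_* .$$

Together with (5.2), this yields
$$(1-s^2)(2-s)^2\le4s^3 .$$
On $(0,1)$ the left side is decreasing and the right side is increasing. At $s=9/14$ they equal $41515/38416$ and $40824/38416$, respectively. Hence $s>9/14$. ∎

## 6. Cubic forms and the proof of Theorem C

Put $r_*=\arccos(-9/14)$, which is slightly larger than $130^\circ$. By Theorem 5.1, Corollary 2.3(2) and (F), the inclusion
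$$i:M_<(S^2;r)\to M_<(S^2;r_*)$$
is a homotopy equivalence for every $r\in(2\pi/3,r_*]$. So it suffices to treat one $r$ close to $2\pi/3$. For such $r$, we will factor $i$ through $S^9$ up to homotopy.

The homogeneous cubic polynomials on $\mathbb R^3$ form a 10-dimensional space. Give it the norm $\|p\|=\max_{S^2}|p|$, and let $\mathcal S\cong S^9$ be its unit sphere. For $p\in\mathcal S$, put
$$U_p=\{x\in S^2:p(x)\ge\tfrac13\}.$$
Let $\Phi^p_t$ be the flow of the spherical gradient $\nabla p$. It maps $U_p$ into itself for $t\ge0$.

**Lemma 6.1.** *Two points of $U_p$ at distance less than $r_*$ remain so under $\Phi^p_t$ for all $t\ge0$. Moreover, there is $T>0$ such that $\operatorname{diam}\Phi_T^p(U_p)<r_*$ for all $p\in\mathcal S$.*

*Proof.* We claim that $D_{\nabla p}(x,y)>0$ whenever $x,y\in U_p$ and $x\cdot y\le-9/14$. The set of such triples $(p,x,y)$ is compact. So the claim gives a uniform positive lower bound for the derivative of $x\cdot y$ on this set, and both assertions follow.

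Since $p$ is odd, $y\ne-x$. Write $x,y=tm\pm\sqrt{1-t^2}\,e$, with $m,e$ orthonormal and $t>0$. Then $x\cdot y=2t^2-1$, so $t^2\le5/28$. The function
$$h(\tau)=\tfrac12\Big(p\big(\tau m+\sqrt{1-\tau^2}\,e\big)+p\big(\tau m-\sqrt{1-\tau^2}\,e\big)\Big)$$
is a linear combination of $\tau$ and $\tau^3$. It satisfies
$$h(t)\ge\tfrac13,\qquad h(1)=p(m)\ge-1,\qquad D_{\nabla p}(x,y)=4t(1-t^2)h'(t).$$
Checking on $\tau$ and $\tau^3$ gives the identity
$$\frac{1-t^2}{2t^2}\,h'(t)=h(1)+\kappa(t)h(t),\qquad \kappa(t)=\frac{1-3t^2}{2t^3}.$$
On our range $\kappa$ is positive and decreasing, and $\kappa^2=1183/125>9$ at $t^2=5/28$. So $\kappa(t)>3$, and $h'(t)>0$. ∎

The next lemma uses the linear programming method of Delsarte, Goethals and Seidel [DGS]. Define the cubic form
$$p_\mu(z)=\int\big(65(x\cdot z)^3-16(x\cdot z)|z|^2\big)\,d\mu(x).$$

**Lemma 6.2.** *If $r>2\pi/3$ is sufficiently close to $2\pi/3$, then $\int p_\mu\,d\mu>\frac13\|p_\mu\|$ for every $\mu\in M_<(S^2;r)$. In particular, $p_\mu\ne0$.*

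*Proof.* Put $K(t)=65t^3-16t$. On $[-\frac12,1]$,
$$K(t)-(50t^4+3t^2-4)=(2t+1)(1-t)(5t-2)^2\ge0 .$$
So for $r$ close to $2\pi/3$, we have $K(t)\ge50t^4+3t^2-5$ on $[\cos r,1]$.

The Legendre polynomials give positive semidefinite kernels $P_k(x\cdot y)$ on $S^2$, and
$$t^2=\tfrac13+\tfrac23P_2,\qquad t^4=\tfrac15+\tfrac47P_2+\tfrac8{35}P_4,\qquad K=26P_3+23P_1 .$$
Therefore
$$I:=\int p_\mu\,d\mu=\iint K(x\cdot y)\,d\mu(x)\,d\mu(y)\ge10+1-5=6 .$$
The Cauchy–Schwarz inequality for the kernel $K$ gives $p_\mu(z)^2\le K(1)\,I=49I$ for $z\in S^2$. Hence $I/\|p_\mu\|\ge\sqrt6/7>\frac13$. ∎

**Proof of Theorem C.** Take $r$ as in Lemma 6.2, and write $M=M_<(S^2;r)$. Define
$$\Theta:M\to\mathcal S,\qquad \Theta(\mu)=p_\mu/\|p_\mu\| .$$
This map is continuous, and it is odd for the antipodal action on measures.

By compactness, there is a finite set $X\subset S^2$ such that every $p\in\mathcal S$ exceeds $\frac13$ somewhere on $X$. Let $\nu_p$ be the probability measure on $X$ with weights proportional to $(p(x)-\frac13)_+$. By Lemma 6.1, $j(p)=(\Phi^p_T)_*\nu_p$ defines a continuous map $j:\mathcal S\to M_<(S^2;r_*)$.

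We claim that $i\simeq j\circ\Theta$. Given $\mu\in M$, fix $p=\Theta(\mu)$ and perform three moves.

1. Reweight $\mu$ by $(p-\frac13)_+$. This is possible by Lemma 6.2, and the result is supported in $U_p$.
2. Push forward by $\Phi^p_t$ for $0\le t\le T$. By Lemma 6.1, the diameter stays below $r_*$.
3. Move linearly to $j(p)$. Both ends are supported in $\Phi^p_T(U_p)$, which has diameter less than $r_*$.

Each move is continuous in $\mu$, which proves the claim.

Since $i$ is a homotopy equivalence, $\Theta$ has a left homotopy inverse. So $M$ is simply connected, and $\Theta_*$ embeds $\widetilde H_*(M)$ as a direct summand of $\widetilde H_*(S^9)$. By (F) and Whitehead's theorem, either $\Theta$ is a homotopy equivalence or $M$ is contractible.

If $M$ were contractible, we could build an odd map $S^{10}\to M$ by extending over one hemisphere in each dimension and using the antipodal action for the other. Composing with $\Theta$ would give an odd map $S^{10}\to S^9$, contrary to the Borsuk–Ulam theorem. So $M\simeq S^9$, and (F) gives the same for the complex. ∎

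Unlike the endpoint $\xi_n$ in Theorem A, the endpoint $r_*$ in Theorem C is not claimed to be sharp.
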